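\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,a4,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dra}{\dashrightarrow}

\begin{document}

\title{Birational groups that are regularizable only elementwise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every field and in every dimension at least 7, we construct a finitely generated group of Cremona transformations that cannot be regularized, although each of its elements can.
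\end{abstract}
\maketitle

\section{Statement and context}

Throughout, $\bfk$ is an arbitrary field and a {\bf variety} is an integral separated scheme of finite type over $\bfk$. A {\bf pseudo-automorphism} of a variety is a birational self-map that restricts to an isomorphism between two open subsets with complements of codimension $\ge 2$. A subgroup of $\Bir(X)$ is {\bf regularizable} if some birational map $X\dra Y$ conjugates it into $\Aut(Y)$, and {\bf pseudo-regularizable} if some such map conjugates it into the group of pseudo-automorphisms of $Y$. An element is regularizable if the cyclic group it generates is.

Must a finitely generated subgroup of $\Bir(X)$ be regularizable as soon as all its elements are? This is \cite[Question 1.1]{Lon}; it was first posed, for surfaces and projective models, in \cite[Question 5.1]{LU}. We show that the answer to \cite[Question 1.1]{Lon} is negative.

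\begin{thm}\label{t_main}
For every $d\ge 7$, there is a subgroup $G$ of $\Bir(\PP^d_\bfk)$, generated by four elements, such that every element of $G$ is conjugate to an automorphism of a smooth affine variety, while $G$ is not regularizable, nor even pseudo-regularizable.
\end{thm}

This is the case $m=2$ of the next theorem, which shows that testing pairs or triples of elements does not help either.

\begin{thm}\label{t_rank}
Let $m\ge 2$ and $d\ge m+5$. There are a subgroup $G$ of $\Bir(\PP^d_\bfk)$, generated by $m+2$ elements, and a surjective homomorphism $\lambda:G\to\Z^m$ such that:
\begin{enumerate}
\item every finitely generated subgroup $H\subset G$ for which $\lambda(H)$ has infinite index in $\Z^m$ is conjugate to a group of automorphisms of a smooth affine variety;
\item $G$ is not pseudo-regularizable.
\end{enumerate}
In particular, any $m-1$ elements of $G$ can be regularized simultaneously.
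\end{thm}

\begin{rem}
We prove nothing in dimension $\le 6$. Nor do we treat the variant of the question in which all models are required to be projective, since our elements are regularized on affine varieties. The two notions of regularization already differ for a single transformation; see \cite{Kuz} for a comparison.
\end{rem}

Lonjou and Urech \cite{LU} make $\Bir(X)$ act on a CAT(0) cube complex $\mathcal{C}^0(X)$, in such a way that a subgroup fixes a vertex exactly when it is pseudo-regularizable. Theorem \ref{t_main} therefore shows that this action need not be decent in the sense of \cite{LPU}:

\begin{cor}
For $d\ge 7$, some finitely generated subgroup of $\Bir(\PP^d_\bfk)$ fixes no vertex of $\mathcal{C}^0(\PP^d_\bfk)$, although each of its elements fixes one.\qed
\end{cor}

The earlier results on the question are positive, and concern surfaces and projective models. Genevois, Lonjou and Urech \cite{GLU} settled the case of a finite ground field. Lonjou, Przytycki and Urech \cite{LPU} settled the case of groups preserving a rational fibration, and that of groups all of whose elements have iterates of bounded degree; the latter answered a question of Favre. Their method is pursued in \cite{Kar}. As for abstract actions on CAT(0) cube complexes, a finitely generated group of elliptic isometries has a fixed point if the dimension is finite \cite{Sag}, or more generally if there is no infinite cube \cite{GLU}. Without such an assumption, infinite torsion groups provide counterexamples, see for instance \cite{Osa}. The issue is thus whether this behavior can occur among birational transformations.

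Following Cantat and Cornulier \cite{CC}, we read regularizability off the action on divisorial valuations. Our group has an orbit made of infinitely many hypersurfaces of the affine space, and of infinitely many divisors at infinity; this forbids regularization. The divisors at infinity are arranged in a chain of larger and larger discrete tori, along which no single element can travel far. An element is then regularized by adding finitely many of these divisors, so that the model is a finite union of translates of one chart, as in \cite{Cor}.

The main work is to realize the chain of tori by birational maps that contract no unwanted hypersurface. We do so by proving that every reversible counter machine can be simulated, on a set of valuations, by automorphisms of an affine space over $\bfk[t^{\pm1}]$ (Proposition \ref{p_simul}). Counter machines go back to Minsky \cite{Min}, and the device of recording an instruction, executing it and erasing the record comes from Bennett's reversible computation \cite{Ben}. Counters are also stored in exponents in \cite{Pos}, for a simulation by polynomial maps that are not required to be invertible.

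\section{Divisors, boxes, and reformulation of the theorem}\label{s_boxes}

Let $K$ be the function field of a variety. By {\bf valuation} we mean a discrete valuation of $K$, trivial on $\bfk$, with value group $\Z$. A birational transformation $g$ acts on $K$ by pullback, and on valuations by $(g\cdot v)(f)=v(g^*f)$.

For a variety $Y$ with function field $K$, let $\D(Y)$ be the set of valuations given by the prime divisors of the normalization of $Y$. Pseudo-automorphisms of $Y$ preserve $\D(Y)$. Any two such varieties $U,Y$ have a dense open subset in common, so $\D(U)\triangle\D(Y)$ is finite. We only need the following easy half of the criterion of \cite{CC}.

\begin{lem}\label{l_obstruction}
Let $G\subset\Bir(U)$. If some $G$-orbit has infinitely many elements in $\D(U)$ and infinitely many outside $\D(U)$, then $G$ is not pseudo-regularizable.
\end{lem}
\begin{proof}
If $G$ acts by pseudo-automorphisms on $Y$, then $\D(Y)$ contains this orbit or is disjoint from it. Either way $\D(U)\triangle\D(Y)$ is infinite, which is impossible.
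\end{proof}

From now on
\[S=\bfk[t^{\pm1}][x_1,\dots,x_n],\qquad K=\bfk(t,x_1,\dots,x_n),\]
and we identify $\Bir(\Spec\,S)$ with $\Bir(\PP^{n+1}_\bfk)$.

\begin{defn}
Let $e\in\Z^n$ satisfy $\sum_je_j=0$, and let $I\subset\{1,\dots,n\}$. Set
\[\xi_j=t^{-e_j-1}x_j\quad(j\in I),\qquad \xi_j=t^{-e_j-1}(x_j-t^{e_j})\quad(j\notin I).\]
The polynomial ring $R(e,I)=\bfk[t,\xi_1,\dots,\xi_n]$ is called a {\bf box}, with {\bf coordinates} $\xi_j$. Its {\bf valuation} is the $t$-adic one.
\end{defn}

A box $R$ with valuation $v$ satisfies $R[t^{-1}]=S$ and $R=\{f\in S:v(f)\ge0\}$. It should be pictured as a polydisc over $\bfk(\!(t))$: the variable $x_j$ is $t^{e_j}+O(t^{e_j+1})$ when $j\notin I$, and is $O(t^{e_j+1})$ when $j\in I$. The condition $\sum e_j=0$ says that all our polydiscs have the same volume.

\begin{lem}\label{l_recognize}
Let $R,R'$ be boxes, with coordinates $\xi_j,\xi'_j$ and valuations $v,v'$, and let $g$ be a birational transformation. Then $g\cdot v=v'$ in each of the following cases:
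\begin{enumerate}
\item[(a)] $g^*$ is a $\bfk[t^{\pm1}]$-automorphism of $S$ with Jacobian determinant $1$, and $g^*\xi'_j\in R$ for all $j$;
\item[(b)] $\xi'_j=\xi_j$ and $v(g^*\xi_j-\xi_j)\ge1$ for all $j$, and $v(g^*t-t)\ge2$.
\end{enumerate}
\end{lem}
\begin{proof}
In both cases $v(g^*t)=1$ and $v(g^*\xi'_j)\ge0$. Moreover the residues of the $g^*\xi'_j$ are algebraically independent over $\bfk$. This is clear in case (b). In case (a), the Jacobian determinant of the $g^*\xi'_j$ with respect to the $\xi_j$ is $t^{\sum e_j-\sum e'_j}=1$; it is still $1$ modulo $t$, which implies independence in any characteristic.

Now a nonzero $f\in R'$ has the form $t^a(F(\xi')+tf')$, with $a=v'(f)$, $F$ a nonzero polynomial over $\bfk$, and $f'\in R'$. By the above, $v(g^*f)=a$.
\end{proof}

A family of boxes $(R_\sigma)_{\sigma\in\Sigma}$ is {\bf disjoint} if for every $\sigma$ there is $\delta_\sigma\in S$ with
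\begin{equation}\label{e_disjoint}
\delta_\sigma\in1+tR_\sigma,\qquad\delta_\sigma\in tR_\rho\quad\text{for all }\rho\ne\sigma.
\end{equation}
The corresponding valuations $v_\sigma$ are then pairwise distinct. Theorem \ref{t_rank} will be deduced from the following statement about valuations.

\begin{thm}\label{t_val}
Let $m\ge2$ and $n=m+4$. There are an infinite disjoint family of boxes $(R_\sigma)_{\sigma\in\Sigma}$, an index $o\in\Sigma$, a subgroup $G\subset\Bir(\PP^{n+1}_\bfk)$ generated by $m+2$ elements, and a surjective homomorphism $\lambda:G\to\Z^m$ such that, for $U=\Spec\,R_o$:
\begin{enumerate}
\item for every finitely generated $H\subset G$ with $\lambda(H)$ of infinite index, there is a finite subset $J\subset\Sigma$ containing $o$ such that $\D(U)\cup\{v_\sigma:\sigma\in J\}$ is $H$-invariant;
\item the orbit $G\cdot v_o$ contains all the $v_\sigma$, and infinitely many elements of $\D(U)$.
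\end{enumerate}
\end{thm}

\begin{rem}\label{r_DU}
Here $U\simeq\Aff^{n+1}$ and $\Spec\,S=U\smallsetminus\{t=0\}$. So $\D(U)$ is the disjoint union of $\{v_o\}$ and $\D(\Spec\,S)$. The elements of $\D(\Spec\,S)$ vanish on $t$, whereas $v_\sigma(t)=1$. Hence $v_\sigma\notin\D(U)$ for $\sigma\ne o$.
\end{rem}

\section{The last step: gluing finitely many boxes}

\begin{lem}\label{l_glue}
Let $(R_\sigma)_{\sigma\in J}$ be a nonempty finite disjoint family of boxes, and $R_J=\bigcap_{\sigma\in J}R_\sigma$. Then $\Spec\,R_J$ is a smooth affine variety with function field $K$.
\end{lem}
\begin{proof}
The elements $t$ and $\delta_\sigma$ of (\ref{e_disjoint}) belong to $R_J$. As $J$ is finite, $R_J[t^{-1}]=S$. For $f\in R_\sigma$, a large power of $\delta_\sigma$ multiplies $f$ into $R_\rho$ for every $\rho\in J$; thus $R_J[\delta_\sigma^{-1}]=R_\sigma[\delta_\sigma^{-1}]$. Finally $1-\sum_{\sigma\in J}\delta_\sigma$ lies in $tR_\rho$ for every $\rho\in J$, hence in $tR_J$. So $t$ and the $\delta_\sigma$ generate the unit ideal of $R_J$.

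The affine scheme $\Spec\,R_J$ is therefore covered by finitely many open subsets, each isomorphic to an open subset of $\Aff^{n+1}$. It is thus smooth and of finite type over $\bfk$.
\end{proof}

\begin{proof}[Proof that Theorem \ref{t_val} implies Theorem \ref{t_rank}]
First let $d=m+5=n+1$. Given $H$, take $J$ as in Theorem \ref{t_val}. Since $S$ is factorial, Remark \ref{r_DU} shows that the elements of $K$ on which all valuations of $\D(U)\cup\{v_\sigma:\sigma\in J\}$ are nonnegative form the ring
\[\{f\in S:v_\sigma(f)\ge0\text{ for all }\sigma\in J\}=R_J.\]
This ring is therefore $H$-invariant, and $H$ acts by automorphisms on the smooth affine variety $\Spec\,R_J$. On the other hand, Lemma \ref{l_obstruction} applies to the orbit of $v_o$, by Remark \ref{r_DU}. So $G$ is not pseudo-regularizable.

For $d=m+5+l$, let $G$ act on $U\times\Aff^l$, trivially on the second factor. Then $H$ is regularized on $\Spec\,R_J\times\Aff^l$. Extend each valuation of $K$ to the function field of $U\times\Aff^l$, by assigning to a polynomial in the new variables the least valuation of its coefficients. This extension map is injective and $G$-equivariant, and sends $\D(U)$ into $\D(U\times\Aff^l)$. The extensions of the $v_\sigma$, $\sigma\ne o$, lie outside $\D(U\times\Aff^l)$, by the argument of Remark \ref{r_DU}. So Lemma \ref{l_obstruction} still applies.
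\end{proof}

\section{Counter machines and elementary automorphisms}

In this section $r\ge1$ and $n=r+3$. We denote by $\eps_1,\eps_2,\dots$ the standard basis vectors. An {\bf elementary automorphism} of $\Spec\,S$ adds to one variable $x_j$ an element of $S$ not involving $x_j$, and fixes $t$ and the other variables. Its Jacobian determinant is $1$. Given two families of boxes $\B,\B'$ indexed by the same nonempty set $\Sigma$, with valuations $v_\sigma,v'_\sigma$, we write $\B\sim\B'$ if a single product $g$ of elementary automorphisms satisfies $g\cdot v_\sigma=v'_\sigma$ for all $\sigma\in\Sigma$. This is an equivalence relation.

A {\bf code} is a map $c=(c_1,\dots,c_{n-1}):\Sigma\to\Z^{n-1}$ such that the two functions $\mu(c)=\sum_jc_j$ and $\sum_jjc_j$ are bounded on $\Sigma$. Then the functions
\[\ell_i(c)=\sum_j(i-j)c_j\qquad(1\le i\le n-1)\]
are bounded too. Put $c_0=c_n=0$ and $e_j=c_j-c_{j-1}$ for $1\le j\le n$, so that $\sum e_j=0$. The code defines families of boxes
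\[\B(c)=\big(R(e(\sigma),\emptyset)\big)_{\sigma\in\Sigma},\qquad\B_i(c)=\big(R(e(\sigma),\{i,i+1\})\big)_{\sigma\in\Sigma}.\]

Changing $c_i$ only affects $e_i$ and $e_{i+1}$. We will carry out such a change by acting on $x_i$ and $x_{i+1}$, under the control of the other variables. So we need to know what the other variables can detect. Let $S_i$ be the ring of polynomials over $\bfk[t^{\pm1}]$ in the $x_j$, $j\ne i,i+1$. Let $R_{i,\sigma}\subset S_i$ be the $\bfk[t]$-algebra generated by the coordinates $\xi_j$, $j\ne i,i+1$, of $R(e(\sigma),\emptyset)$. It is contained in the boxes of index $\sigma$ of both $\B(c)$ and $\B_i(c)$.

\begin{defn}
An element $P\in S_i$ {\bf reads} a function $f:\Sigma\to\Z$ if $P\in t^{f(\sigma)}(1+tR_{i,\sigma})$ for all $\sigma$. An element $\delta\in S_i$ {\bf decides} a subset $E\subset\Sigma$ if $\delta\in1+tR_{i,\sigma}$ for $\sigma\in E$ and $\delta\in tR_{i,\sigma}$ for $\sigma\notin E$. If such elements exist, we say that $f$ is {\bf $i$-readable}, respectively that $E$ is {\bf $i$-decidable}, for the code $c$.
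\end{defn}

Note that these notions do not depend on the coordinate $c_i$ of the code.

\begin{lem}\label{l_read}
Fix a code $c$ and an index $i$.
\begin{enumerate}
\item Constant functions and sums of $i$-readable functions are $i$-readable. The $i$-decidable subsets form a Boolean algebra.
\item If $f$ is $i$-readable and bounded below, its fibers are $i$-decidable.
\item A bounded function with $i$-decidable fibers is $i$-readable. Hence if $f$ is bounded and $i$-readable, so is $\psi\circ f$ for every map $\psi:\Z\to\Z$.
\item Every integral linear combination of the $c_j$, $j\ne i$, is $i$-readable. In particular $\ell_i(c)$ is $i$-readable.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Use the powers of $t$, products, and $1-\delta$.

(2) Adding a constant to $f$, it is enough to decide $\{f=0\}$. Let $P$ read $f$, and let $b\ge1$ satisfy $f\ge-b$. Choose successively integers $M_1,\dots,M_b$ with $M_l>b(1+M_1+\dots+M_{l-1})$, and set
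\[\delta=P\prod_{l=1}^b(1-t^lP)^{M_l}.\]
Fix $\sigma$ and write $R=R_{i,\sigma}$. If $f(\sigma)=0$ then $\delta\in1+tR$, and if $f(\sigma)>0$ then $\delta\in tR$. Suppose that $f(\sigma)=-a<0$. Then $1-t^lP$ lies in $R$ for $l>a$, in $tR$ for $l=a$, and in $t^{-b}R$ for $l<a$; also $P\in t^{-b}R$. By the choice of $M_a$, we get $\delta\in tR$.

(3) If $\delta_a$ decides $\{f=a\}$, then $f$ is read by $\sum_at^a\delta_a^M$, where $a$ ranges over the values of $f$ and $M>\max f-\min f$. The second assertion follows, using (1) and (2).

(4) For $j\ne i,i+1$, the variable $x_j$ reads $e_j$. So $x_1\cdots x_j$ reads $f_j:=c_j$ when $j<i$, and $x_{j+1}\cdots x_n$ reads $f_j:=-c_j$ when $j>i$. Hence $\ell_i(c)=\sum_{j\ne i}|i-j|f_j$ is $i$-readable. It is bounded, so $-\ell_i(c)$ is $i$-readable by (3). As all the coefficients $|i-j|$ are at least $1$, each $-f_j$ is the sum of $-\ell_i(c)$ and of a combination of the $f_l$ with coefficients in $\N$. Thus all the $\pm c_j$, $j\ne i$, are $i$-readable.
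\end{proof}

\begin{lem}\label{l_step}
Let $c$ be a code such that $\mu(c)$ is $i$-readable. Then:
\begin{enumerate}
\item $\B(c)\sim\B_i(c)$;
\item $\B(c)\sim\B(c+f\eps_i)$ for every bounded $i$-readable function $f$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{l_read}(3), $-\mu(c)$ is $i$-readable as well. With Lemma \ref{l_read}(4), it follows that every integral linear combination of $c_1,\dots,c_{n-1}$ is $i$-readable.

(1) Let $P$ and $P'$ read $e_i$ and $e_{i+1}$, and let $g$ subtract $P$ from $x_i$ and $P'$ from $x_{i+1}$. In the box $R=R(e(\sigma),\emptyset)$ we have $x_i-P\in t^{e_i+1}R$ and $x_{i+1}-P'\in t^{e_{i+1}+1}R$. So Lemma \ref{l_recognize}(a) applies.

(2) The function $f$ is a finite sum of functions $\pm\mathbf{1}_E$, with $E$ an $i$-decidable subset. Adding such a function to $c_i$ gives a code that again satisfies the hypothesis. Since $\sim$ is an equivalence relation, and in view of (1), it is enough to show that $\B_i(c)\sim\B_i(c+\mathbf{1}_E\eps_i)$. The exponents of the second code are the same as those of $c$, except that on $E$ the pair $(e_i,e_{i+1})$ becomes $(e_i+1,e_{i+1}-1)$.

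Let $\delta$ decide $E$, let $P$ read $e_i-e_{i+1}+1$, let $P'$ read $e_{i+1}-e_i-1$, and put $Q=\delta P'$. Let $g$ be the product of two elementary automorphisms that first subtracts $Qx_i$ from $x_{i+1}$, and then adds $Px_{i+1}$ to $x_i$:
\[g^*x_i=(1-PQ)x_i+Px_{i+1},\qquad g^*x_{i+1}=x_{i+1}-Qx_i.\]
Let $R=R(e(\sigma),\{i,i+1\})$, so that $x_i\in t^{e_i+1}R$ and $x_{i+1}\in t^{e_{i+1}+1}R$. Then $Px_{i+1}\in t^{e_i+2}R$.

If $\sigma\in E$, then $1-PQ\in tR$ and $Qx_i\in t^{e_{i+1}}R$, so
\[g^*x_i\in t^{e_i+2}R,\qquad g^*x_{i+1}\in t^{e_{i+1}}R.\]
If $\sigma\notin E$, then $PQ\in tR$ and $Qx_i\in t^{e_{i+1}+1}R$, so
\[g^*x_i\in t^{e_i+1}R,\qquad g^*x_{i+1}\in t^{e_{i+1}+1}R.\]
In both cases we conclude by Lemma \ref{l_recognize}(a).
\end{proof}

We now specify the machines to be simulated.

\begin{defn}
A {\bf configuration space} is a nonempty subset $\Sigma\subset\N^{r+1}$, whose elements are written $\sigma=(q,z_1,\dots,z_r)$, on which $q$ is bounded. We call $q$ the {\bf state} and the $z_j$ the {\bf counters}. A {\bf test} is a finite Boolean combination of subsets $\{\sigma\in\Sigma:f(\sigma)=0\}$, where $f$ is an affine function with integer coefficients that is bounded below on $\Sigma$. A {\bf move} is a permutation $\pi$ of $\Sigma$ such that each of the two maps $\sigma\mapsto\pi^{\pm1}(\sigma)-\sigma$ takes finitely many values, and has tests as fibers.
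\end{defn}

The {\bf standard code} of a configuration space is the restriction of the injective linear map
\begin{equation}\label{e_code}
c_1=q+\sum_{j=1}^rjz_j,\qquad c_2=-q-\sum_{j=1}^r(j+1)z_j,\qquad c_{j+2}=z_j\quad(1\le j\le r).
\end{equation}
It satisfies $\mu(c)=0$ and $\sum jc_j=-q$. So it is a code, and $\ell_i(c)=q$ for all $i$. The {\bf standard boxes} $R_\sigma$ are those of the family $\B_1(c)$; we write $v_\sigma$ for their valuations.

\begin{prop}\label{p_simul}
The standard boxes of a configuration space form a disjoint family. For every move $\pi$, there is a product $g$ of elementary automorphisms such that $g\cdot v_\sigma=v_{\pi(\sigma)}$ for all $\sigma\in\Sigma$.
\end{prop}
\begin{proof}
The functions $q,z_1,\dots,z_r$ are integral linear combinations of $c_2,\dots,c_{n-1}$. By Lemma \ref{l_read}, all affine functions with integer coefficients are therefore $1$-readable for $c$, and all tests are $1$-decidable. Singletons are tests, and this gives (\ref{e_disjoint}).

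Put $c'=c\circ\pi$, which is a code with $\mu(c')=0$. We have to show that $\B_1(c)\sim\B_1(c')$. By Lemma \ref{l_step}(1), this amounts to $\B(c)\sim\B(c')$.

The map $\Delta=c'-c$ has the same fibers as $\sigma\mapsto\pi(\sigma)-\sigma$. Number them, to get a bounded function $\gamma:\Sigma\to\N$ with the same fibers as $\Delta$. Each fiber $E$ is a test, so is $1$-decidable for $c$. Its image $\pi(E)$ is a fiber of $\sigma\mapsto\pi^{-1}(\sigma)-\sigma$, so is a test too; and an element that decides $\pi(E)$ for $c$ decides $E$ for $c'$. Thus every integer-valued function of $\gamma$ is $1$-readable both for $c$ and for $c'$.

We record $\gamma$ in the first coordinate, update the other coordinates one at a time, and then erase the record. Choose an integer $L$ with
\[L>2\,\Big|q+\sum_{1<j<i}(i-j)\Delta_j\Big|\quad\text{on }\Sigma,\quad\text{for }2\le i\le n-1,\]
and define codes
\[c^{(1)}=c+L\gamma\,\eps_1,\qquad c^{(i)}=c^{(i-1)}+\Delta_i\,\eps_i\quad(2\le i\le n-1).\]
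Then $c^{(n-1)}=c'+(L\gamma-\Delta_1)\eps_1$. Lemma \ref{l_step}(2), applied with $i=1$ to $c$ and to $c'$, gives
\[\B(c)\sim\B(c^{(1)}),\qquad\B(c')\sim\B(c^{(n-1)}).\]
Now let $2\le i\le n-1$. We have
\[\ell_i(c^{(i-1)})=(i-1)L\gamma+q+\sum_{1<j<i}(i-j)\Delta_j.\]
By the choice of $L$, the value of $\ell_i(c^{(i-1)})$ determines that of $\gamma$. By Lemma \ref{l_read}(3) and (4), every integer-valued function of $\gamma$ is thus $i$-readable for $c^{(i-1)}$. This applies to $\Delta_i$, and to $\mu(c^{(i-1)})=L\gamma+\sum_{1<j<i}\Delta_j$. So $\B(c^{(i-1)})\sim\B(c^{(i)})$ by Lemma \ref{l_step}(2). Altogether $\B(c)\sim\B(c')$.
\end{proof}

\section{The construction}

Fix $m\ge2$, and let $r=m+1$ and $n=m+4$. For $N\ge1$, consider the discrete torus $T_N=(\Z/4N\Z)^m$. Its {\bf entrance} is the origin $0_N$. Its {\bf exit} is $p_N=2N\eps_{j(N)}$, where $j(N)\in\{1,\dots,m\}$ is congruent to $N$ modulo $m$. Set
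\[\Sigma=\bigsqcup_{N\ge1}T_N,\qquad o=0_1.\]
Let $\alpha_j$ ($1\le j\le m$) be the permutation of $\Sigma$ that translates every torus by $\eps_j$. Let $\iota$ be the involution that exchanges $p_N$ and $0_{N+1}$ for all $N\ge1$, and fixes all other points. Together these permutations act transitively on $\Sigma$.

\begin{lem}\label{l_tori}
The set $\Sigma$ can be identified with a configuration space with $m+1$ counters, in such a way that $o=(0,\dots,0)$ and that $\alpha_1,\dots,\alpha_m,\iota$ are moves.
\end{lem}
\begin{proof}
We fold each circle $\Z/4N\Z$ onto a segment. For $y\in T_N$, write $y_j=N\beta_j+\rho_j$ with $0\le\beta_j\le3$ and $0\le\rho_j\le N-1$. Define $z_{m+1}=N-1$ and, for $j\le m$,
\[z_j=\rho_j\ \text{ if $\beta_j$ is even},\qquad z_j=N-1-\rho_j\ \text{ if $\beta_j$ is odd}.\]
Let $q$ be the number of the tuple $(\beta_1,\dots,\beta_m,z_{m+1}\bmod m)$, in some numbering of the $4^mm$ possible tuples that gives the number $0$ to the zero tuple. Then $y\mapsto(q,z)$ is injective and maps $o$ to $0$. Since $0\le z_j\le z_{m+1}$, the finitely many conditions
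\begin{equation}\label{e_tests}
q=\text{constant},\qquad z_j=0,\qquad z_j=z_{m+1}
\end{equation}
are tests.

If $\beta_j$ is even and $z_j\ne z_{m+1}$, then $\alpha_j$ adds $1$ to $z_j$. If $\beta_j$ is odd and $z_j\ne0$, it subtracts $1$ from $z_j$. Otherwise it adds $1$ to $\beta_j$ modulo $4$, and leaves the counters unchanged. The inverse $\alpha_j^{-1}$ is described in the same way, with the roles of even and odd exchanged, and with $1$ subtracted from $\beta_j$ in the last case.

The exits are the points with $z_1=\dots=z_m=0$ and $\beta=2\eps_{j(N)}$, where $j(N)$ is determined by $q$. The entrances other than $o$ are the points with $z_1=\dots=z_m=0$, $\beta=0$ and $z_{m+1}\ne0$. The involution $\iota$ adds $1$ to $z_{m+1}$ at the former and subtracts $1$ at the latter, and the new state is determined by the old one.

So for each of $\pi=\alpha_j^{\pm1}$ and $\pi=\iota$, the vector $\pi(\sigma)-\sigma$ only depends on which of the conditions (\ref{e_tests}) hold at $\sigma$.
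\end{proof}

Let $R_\sigma$ be the standard boxes of this configuration space. By Proposition \ref{p_simul}, there are automorphisms $g_1,\dots,g_m,s$ of $\Spec\,S$ with
\[g_j\cdot v_\sigma=v_{\alpha_j(\sigma)},\qquad s\cdot v_\sigma=v_{\iota(\sigma)}\qquad(\sigma\in\Sigma).\]
They spread $v_o$ over infinitely many divisors at infinity. One more generator will spread it over infinitely many hypersurfaces of $U=\Spec\,R_o$. We have $R_o=\bfk[t,u_1,\dots,u_n]$, where
\[x_1=tu_1,\qquad x_2=tu_2,\qquad x_j=1+tu_j\quad(j\ge3).\]
Define automorphisms $h_1,h_2$ of $U$, each changing only one of the coordinates $t,u_1,\dots,u_n$, by
\[h_1^*t=t+u_1^6,\qquad h_2^*u_1=u_1+t+t^2u_3.\]
Put $h=h_2\circ h_1$.

\begin{lem}\label{l_henon}
The automorphism $h$ of $U$ fixes $v_\sigma$ for every $\sigma\ne o$, and the orbit of $v_o$ under $h$ is infinite.
\end{lem}
\begin{proof}
Fix $\sigma\ne o$. Write $v=v_\sigma$, let $\xi_j$ be the coordinates of $R_\sigma$, and let $a=e_1=q+\sum jz_j\ge1$. Then $v(u_1)=a$, and $v(x_j)=e_j$ for $j\ge3$. By (\ref{e_code}),
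\[e_3=q+z_1+\sum_{j=1}^r(j+1)z_j,\qquad e_j=z_{j-2}-z_{j-3}\quad(4\le j<n),\qquad e_n=-z_r.\]
Hence $e_3\ge a$, and $e_j\le3a$ for all $j\ge3$.

The map $h_2$ fixes $t,x_2,\dots,x_n$, and $h_2^*x_1=x_1+t^2x_3$. So $h_2^*\xi_1-\xi_1=t^{1-a}x_3$ has valuation at least $1$, and $h_2$ fixes $v$ by Lemma \ref{l_recognize}(b).

Put $\eta=u_1^6/t$, so that $v(\eta)=6a-1$. Then $h_1^*$ multiplies $t$, $x_1$ and $x_2$ by $1+\eta$, and
\[h_1^*x_j=x_j+\eta(x_j-1)=x_j\,(1+\eta-\eta/x_j)\qquad(j\ge3).\]
Here $v(\eta/x_j)\ge3a-1\ge2$. So $h_1^*$ multiplies each of $t,x_1,\dots,x_n$, and hence each Laurent monomial in them, by a factor $\theta$ with $v(\theta-1)\ge2$. Each $\xi_j$ is a sum of at most two Laurent monomials, up to sign, of valuation $\ge-1$. Therefore $v(h_1^*\xi_j-\xi_j)\ge1$, and $h_1$ fixes $v$ by Lemma \ref{l_recognize}(b).

For the second assertion, consider the polynomials $F_l=(h^l)^*t$ and $F'_l=(h^l)^*u_1$ in $R_o$. They satisfy
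\[F_{l+1}=F_l+(F'_l)^6,\qquad F'_{l+1}=F'_l+F_{l+1}+u_3F_{l+1}^2.\]
By induction $\deg F'_l\ge\deg F_l$, with $\deg F_{l+1}=6\deg F'_l$ and $\deg F'_{l+1}=2\deg F_{l+1}+1$. So the irreducible polynomials $F_l$ have pairwise distinct degrees. Since $h^{-l}\cdot v_o$ is the $F_l$-adic valuation, these valuations are pairwise distinct.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_val}]
Let $G=\langle g_1,\dots,g_m,s,h\rangle$. The family $(R_\sigma)$ is disjoint by Proposition \ref{p_simul}, and we identify $\sigma$ with $v_\sigma$. By Remark \ref{r_DU}, the sets $\D(U)$ and $\Sigma$ meet only in $o$. The group $G$ acts on their union as follows:
\begin{itemize}
\item $g_j$ and $s$ permute $\D(U)\smallsetminus\{o\}=\D(\Spec\,S)$, and act on $\Sigma$ as $\alpha_j$ and $\iota$;
\item $h$ permutes $\D(U)$, and fixes $\Sigma\smallsetminus\{o\}$ pointwise.
\end{itemize}
Assertion (2) follows from the transitivity on $\Sigma$ and from Lemma \ref{l_henon}.

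For a word $w$ in the generators and their inverses, let $\lambda(w)\in\Z^m$ be the vector of exponent sums of $g_1,\dots,g_m$. Let $\nu\in\Z^m$ be a primitive vector, and $C=\max_j|\nu_j|$. Some coordinate of $\nu$ is odd, so there are arbitrarily large $N$ for which $\nu_{j(N)}$ is odd. For such an $N$ and for $y\in T_N$, let $\varphi(y)\in\{0,\dots,2N\}$ be the distance from $\sum\nu_jy_j$ to $0$ in the cycle $\Z/4N\Z$. Then $\varphi(0_N)=0$ and $\varphi(p_N)=2N$. Hence $s$ and $h$ fix every point of $T_N$ where $0<\varphi<2N$, while $g_j^{\pm1}$ changes $\varphi$ by at most $C$. By induction on the length, we obtain the following for every $L$ with $N>(L+1)C$:
\begin{equation}\label{e_translate}
\begin{gathered}
\text{if $y\in T_N$, $|\varphi(y)-N|\le C$, and $w$ has length $\le L$,}\\
\text{then }w\cdot y=y+\lambda(w).
\end{gathered}
\end{equation}

Apply this with $\nu=\eps_1$ and $y=N\eps_1$. If $w$ represents the identity of $G$, we get $\lambda(w)\in4N\Z^m$ for arbitrarily large $N$, so $\lambda(w)=0$. Thus $\lambda$ defines a homomorphism $G\to\Z^m$, which is clearly surjective.

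Now let $H$ be as in (1). Choose a finite symmetric set of words generating $H$, of lengths at most $L$. Choose a primitive vector $\nu$ orthogonal to $\lambda(H)$, and then $N>(L+1)C$ with $\nu_{j(N)}$ odd. Define
\[J=T_1\cup\dots\cup T_{N-1}\cup\{y\in T_N:\varphi(y)\le N\},\qquad W=\D(U)\cup J.\]
The set $J$ is finite and contains $o$, since $N\ge2$. The generator $h$ preserves $W$. So does $s$, because $p_{N-1}$ and $0_N$ both belong to $J$, while $p_N$ and $0_{N+1}$ do not. Finally, $g_j^{\pm1}$ can only take a point $y\in W$ out of $W$ if $y\in T_N$ and $|\varphi(y)-N|\le C$.

Suppose that one of the chosen words $w$ maps some $v\in W$ outside $W$. Applying the letters of $w$ one by one, we can write $w=w_2w_1$ so that $y=w_1\cdot v$ lies in $T_N$ and $|\varphi(y)-N|\le C$. By (\ref{e_translate}), applied to $w_1^{-1}$ and to $w_2$, the points $v=y-\lambda(w_1)$ and $w\cdot v=y+\lambda(w_2)$ both lie in $T_N$. They differ by $\lambda(w)$, which is orthogonal to $\nu$. Hence $\varphi(w\cdot v)=\varphi(v)\le N$, that is, $w\cdot v\in W$, a contradiction. So $W$ is $H$-invariant, which proves (1).
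\end{proof}

\end{document}
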